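\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\Open}{\mathrm{Open}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\Sum}{\mathrm{Sum}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\p}{\textsf{P}}
\newcommand{\np}{\textsf{NP}}

\begin{document}
\title{Polynomial-factor NP-hardness for monotone formulas and cut problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the minimum monotone satisfying assignment (MMSA) problem we are given a formula built from AND and OR gates, and we must satisfy it by setting as few variables as possible to true. We prove that, for an absolute constant $c>0$, it is \np-hard to approximate MMSA within $N^c$ on formulas of size $N$. The best factor previously known to be \np-hard was $N^{1/(\log\log N)^{O(1)}}$. We deduce polynomial-factor \np-hardness for \textsc{Label Cut} on series-parallel graphs and for \textsc{Directed Multicut} on acyclic graphs, and we rule out an $N^c$-approximation for \textsc{Directed Sparsest Cut} unless $\p=\np$. Bounds of this strength were known to follow from the sliding scale conjecture. Our reductions are deterministic and use no PCP theorem.
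\end{abstract}

\section{Introduction}

A \emph{monotone formula} is a rooted tree whose inner nodes are AND and OR gates and whose leaves are labeled by variables. Its \emph{size} is the number of nodes. A set $C$ of variables \emph{satisfies} the formula if the formula is true when exactly the variables of $C$ are true. The \textsc{Minimum Monotone Satisfying Assignment} (MMSA) problem asks for a smallest set that satisfies a given monotone formula $\Phi$; we write $\Opt(\Phi)$ for the size of such a set.

MMSA can be read as a cut problem. In \textsc{Label Cut}, each edge of a graph carries a label, and we seek the fewest labels whose edges separate two given nodes $s$ and $t$. For example, join $s$ to $t$ by two paths, one with labels $x,y$ and one with labels $y,z$. A set of labels separates $s$ from $t$ exactly when it satisfies $(x\vee y)\wedge(y\vee z)$. One label suffices, although every cut has at least two edges.

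We also treat two classical problems without labels. In both, the input is a directed graph with a list of source--sink pairs, and a set of arcs \emph{separates} a pair if it meets every directed path from the source to the sink. \textsc{Directed Multicut} asks for a smallest set of arcs that separates all pairs. \textsc{Directed Sparsest Cut} asks for a set of arcs that minimizes its size divided by the number of pairs it separates. Throughout, $N$ is the size of the input formula or the number of nodes of the input graph, and logarithms have base~2.

For all of these problems, the known algorithms lose a fixed power of $N$, while the published lower bounds under $\p\neq\np$ are $N^{o(1)}$. The usual route to a polynomial lower bound passes through the \emph{sliding scale conjecture} of Bellare, Goldwasser, Lund and Russell \cite{BGLR}. In the form needed, it asserts that \np\ has polynomial-size PCPs with constantly many queries, a polynomial alphabet and polynomially small error. The conjecture has been open since 1993. We show that the lower bounds can be proved without it.

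\subsection{Previous literature}

MMSA goes back to Goldwasser and Motwani \cite{GM} and to Alekhnovich, Buss, Moran and Pitassi \cite{ABMP}. Dinur and Safra \cite{DS} proved \np-hardness within $2^{(\log N)^{1-o(1)}}$, even for formulas of depth three. With the PCP of Dinur, Harsha and Kindler \cite{DHK}, their reduction gives the factor $N^{1/(\log\log N)^{O(1)}}$. Polynomial lower bounds are known under average-case conjectures about planted dense subgraphs and subhypergraphs; see Charikar, Naamad and Wirth \cite{CNW} for circuits, and Chlamt\'a\v{c}, Makarychev and Vakilian \cite{CMV} for depth three. Umans \cite{Umans} proved polynomial \np-hardness for a more general problem, in which the input circuit is only promised to accept a monotone set. Marx \cite{Marx} and Guruswami, Lin, Ren and Zheng \cite{GLRZ} studied the parameterized version.

Zhang, Cai, Tang and Zhao \cite{ZCTZ} gave an $O(\sqrt{|E|})$-approximation for \textsc{Label Cut} and proved \np-hardness within $2^{(\log N)^{1-o(1)}}$. Hassin, Monnot and Segev \cite{HMS} studied the companion problem \textsc{Label Path}, which asks for an $s$--$t$ path with the fewest distinct labels.

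Agarwal, Alon and Charikar \cite{AAC} gave $\tilde O(N^{11/23})$-approximations for \textsc{Directed Multicut} and \textsc{Directed Sparsest Cut}. Bodwin and Samborska \cite{BS} recently improved the underlying bound on the flow-cut gap. The closest work on lower bounds is that of Chuzhoy and Khanna \cite{CK}. They proved a flow-cut gap of $\tilde\Omega(N^{1/7})$, and hardness within $2^{\Omega(\log^{1-\epsilon}N)}$ for both problems unless $\np\subseteq\textsf{ZPP}$. They also showed that the conjectured PCPs above would give polynomial hardness.

\subsection{Our contributions}

There is an absolute constant $c>0$ for which the following hold.
\begin{itemize}
\item MMSA on formulas is \np-hard to approximate within $N^c$ (Theorem~\ref{thm:mmsa}). This is the main result.
\item \textsc{Label Cut} and \textsc{Label Path} are \np-hard to approximate within $N^c$ on series-parallel graphs (Corollary~\ref{cor:label}).
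\item MMSA reduces to \textsc{Directed Multicut} on acyclic graphs, with polynomial growth in size and a loss of a factor $4$ in the gap. Hence \textsc{Directed Multicut} is \np-hard to approximate within $N^c$ (Theorem~\ref{thm:multicut}). Unless $\p=\np$, \textsc{Directed Sparsest Cut} has no polynomial-time $N^c$-approximation (Corollary~\ref{cor:sparsest}).
\end{itemize}
The main tool is a family of polynomial-size monotone formulas in which a tag of $O(\log n)$ bits determines a string of $n$ bits. This holds even when the set of true variables is polynomially heavier than an honest one (Theorem~\ref{thm:scheme}).

\section{Hardness for Monotone Formulas}\label{sec:mmsa}

In Section~\ref{sec:def} we define the tool just mentioned. In Section~\ref{sec:red} we use it to reduce 3SAT to MMSA.

\subsection{Binding schemes}\label{sec:def}

All formulas from now on are monotone. In intermediate constructions we allow the constant \emph{false}, which is also the value of an empty disjunction. A \emph{weighted} set of variables has a rational weight $w(v)\in(0,1]$ for each variable $v$. The weight of a subset is the sum of the weights of its members. We write $[r]=\{1,\dots,r\}$.

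\begin{definition}
Let $\Sigma$ be a finite alphabet. An \emph{$(r,\Sigma,L)$-scheme} consists of a weighted set $V$ of variables, nonempty sets $S$ of \emph{seeds} and $A$ of \emph{tags}, and a formula $\Open(s,a,j,\sigma)$ over $V$ for each $s\in S$, $a\in A$, $j\in[r]$ and $\sigma\in\Sigma$. We require two properties.
\begin{enumerate}
\item[(S1)] For every $\tau\in\Sigma^r$ there is a set $V_\tau\subseteq V$ of weight at most $1$ with this property: for every seed $s$ there is a tag $a$ such that $V_\tau$ satisfies $\Open(s,a,j,\tau_j)$ for all $j$.
\item[(S2)] For every $C\subseteq V$ of weight at most $L$ there is a seed $s$ with this property: for all $a$ and $j$, the set $C$ satisfies $\Open(s,a,j,\sigma)$ for at most one $\sigma$. We call $s$ \emph{binding} for $C$.
\end{enumerate}
\end{definition}

This resembles a hash with local openings, as used in Kilian's arguments \cite{Kilian}, with a bound on weight in place of a bound on running time. Our variables will stand for answers to questions about $\tau$, as in \cite{DS}. Creating a gap in a monotone formula by an AND over hash functions and an OR over hash values is an idea of Marx \cite{Marx}.

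\begin{definition}
A length $r=r(n)$ is \emph{feasible} if, for every fixed positive integer $b$ and all sufficiently large $n$, an $(r,[n^b],n^b)$-scheme can be written out in full in deterministic time $n^{O(1)}$. The exponent may depend on $b$.
\end{definition}

Thus the numbers of variables, seeds and tags, and the sizes of all formulas, are polynomial in $n$. A scheme also serves for smaller alphabets and smaller $L$. It serves for shorter strings too, by padding them with a fixed symbol. The next theorem is proved in Section~\ref{sec:schemes}.

\begin{theorem}\label{thm:scheme}
The length $r(n)=n$ is feasible.
\end{theorem}

\subsection{The reduction to MMSA}\label{sec:red}

\begin{theorem}\label{thm:mmsa}
For some constant $c>0$, it is \np-hard to approximate MMSA within $N^c$ on formulas of size $N$.
\end{theorem}

\noindent{\bf The reduction:} Let $\chi$ be a 3SAT instance with $n$ variables and at least one clause. We may assume that $n$ is large.
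\begin{enumerate}
\item Construct an $(n,\{0,1\},2n)$-scheme with variable set $V$, and let $K=|V|$.
\item View a clause as the set of pairs $(j,\sigma)$ such that giving variable $j$ the value $\sigma$ satisfies it. Form
\[
\Phi_0=\bigwedge_{s\in S}\ \bigvee_{a\in A}\ \bigwedge_{\text{clauses }B}\ \bigvee_{(j,\sigma)\in B}\Open(s,a,j,\sigma).
\]
\item Give each $v\in V$ its own $\lceil Kw(v)\rceil$ unweighted copies. Replace every occurrence of $v$ by the conjunction of these copies.
\item Take the disjunction of the result with a conjunction of $2nK+1$ fresh variables, so that a satisfying set always exists. Simplify away the constants, and call the final formula $\Phi$.
\end{enumerate}

The size of $\Phi$ is $N=n^{O(1)}$. The following lemma gives a gap of $n$, and so it proves Theorem~\ref{thm:mmsa}.

\begin{lemma}\label{lem:gap}
If $\chi$ is satisfiable, then $\Opt(\Phi)\le 2K$. Otherwise $\Opt(\Phi)>2nK$.
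\end{lemma}
\begin{proof}
If $\tau$ satisfies $\chi$, then $V_\tau$ satisfies $\Phi_0$ by (S1). The copies of its members satisfy $\Phi$, and there are at most $\sum_{v\in V_\tau}(Kw(v)+1)\le 2K$ of them.

Conversely, suppose that a set $X$ of at most $2nK$ variables satisfies $\Phi$. It misses one of the fresh variables. Hence the set $C$ of those $v\in V$ whose copies all lie in $X$ satisfies $\Phi_0$. The weight of $C$ is at most $|X|/K\le 2n$, so $C$ has a binding seed $s$. Take a tag $a$ that makes the disjunction for $s$ true. For each $j$, at most one formula $\Open(s,a,j,\sigma)$ is true. The true ones therefore define a partial assignment, and it satisfies every clause of $\chi$.
\end{proof}

\section{Constructing Binding Schemes}\label{sec:schemes}

We first build a scheme for strings of length about $\log\log n$. We then show that a scheme for short strings lets a formula check the existence of a much longer path. Finally we express the opening of a long string as the existence of such a path. Three applications of the last two steps reach length $n$.

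\subsection{Short strings}

The tag below is indexed by the points of a cube, and position $j$ of the string is attached to direction $j$. The pattern is that of the zigzag codes of Tamo, Wang and Bruck \cite{TWB}.

\begin{lemma}\label{lem:cube}
The length $r=\lfloor\log\log n\rfloor$ is feasible.
\end{lemma}
\begin{proof}
Let $|\Sigma|=L=n^b$ and $k=2^{r-1}$, so that $\frac14\log n<k\le\frac12\log n$. Let $\F$ be the field with $p=2^{40b}$ elements. Then $p^k=n^{O(1)}$ and $p^{k/2}\ge L^5$.

For $j\in[r]$, let $H_j=\{v\in\{0,1\}^r:v_j=1\}$, a set of size $k$. Write $v^j$ for $v$ with coordinate $j$ flipped. Choose an encoding $E_j:\Sigma\to\F^{H_j}$ under which distinct symbols differ in more than $k/2$ coordinates. A greedy search finds one in polynomial time, because a Hamming ball of radius $k/2$ has at most $2^kp^{k/2}$ points and $p^{k/2}/2^k\ge|\Sigma|$.

The scheme has two kinds of variables:
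\begin{itemize}
\item $[j,\sigma]$ for $j\in[r]$ and $\sigma\in\Sigma$, of weight $1/(2r)$;
\item $[j,z,f]$ for $j\in[r]$ and $z,f\in\F^{H_j}$, of weight $1/(2rp^k)$.
\end{itemize}
Seeds $x$ and tags $a$ are vectors in $\F^{\{0,1\}^r}$. Define
\[
\Open(x,a,j,\sigma)=[j,\sigma]\wedge[j,x|_{H_j},f],
\qquad\text{where } f_v=a_v-E_j(\sigma)_v\,x_{v^j}\ \text{ for } v\in H_j .
\]
The scheme has polynomial size.

To prove (S1), fix $\tau$. For the seed $x$, use the tag
\[
a_v=\sum_{i:\,v_i=1}E_i(\tau_i)_v\,x_{v^i}.
\]
In $\Open(x,a,j,\tau_j)$, the entry $f_v$ is this sum without its term $i=j$. If $v\in H_j$ and $i\ne j$, then $v^i\in H_j$. Hence $f$ depends on the seed only through $z=x|_{H_j}$; call it $f_j(z)$. Let $V_\tau$ consist of all variables $[j,\tau_j]$ and $[j,z,f_j(z)]$. This set has weight $1$ and satisfies the required formulas.

To prove (S2), let $C$ have weight at most $L$, and choose $x$ uniformly at random. Put
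\[
\Sigma_j=\{\sigma:[j,\sigma]\in C\},\qquad
\mathcal F_j=\{f:[j,x|_{H_j},f]\in C\}.
\]
Then $|\Sigma_j|\le2rL$, and the expectation of $\sum_j|\mathcal F_j|$ is at most $2rL$. So with probability at least $1/2$ we have $|\mathcal F_j|\le4rL$ for all $j$.

Suppose that, for some tag, two symbols $\sigma\ne\sigma'$ both open at position $j$. Then $\sigma,\sigma'\in\Sigma_j$, and there are $f,f'\in\mathcal F_j$ with
\begin{equation}\label{eq:collision}
\bigl(E_j(\sigma)_v-E_j(\sigma')_v\bigr)\,x_{v^j}=f'_v-f_v\qquad\text{for all }v\in H_j.
\end{equation}
Condition on $x|_{H_j}$. This fixes $\mathcal F_j$, while the entries $x_{v^j}$ for $v\in H_j$ stay uniform and independent. For each choice of $\sigma,\sigma',f,f'$, condition \eqref{eq:collision} prescribes more than $k/2$ of these entries. It therefore holds with probability at most $p^{-k/2}\le L^{-5}$. The probability that some $j$ has both $|\mathcal F_j|\le4rL$ and a solution of \eqref{eq:collision} is thus at most
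\[
r\,(2rL)^2(4rL)^2L^{-5}=64r^5/L<1/2
\]
for large $n$. Hence a binding seed exists.
\end{proof}

\subsection{Checking long paths}

Let $d=d(n)\ge2$ and $D=D(n)\ge2$ be integers computable in time $n^{O(1)}$. Call the pair $(d,D)$ \emph{admissible} if
\[
D\le2^d,\qquad (dD\log n)^d=n^{O(1)},\qquad\text{and the length $3dD$ is feasible.}
\]
Put $R=D^d$, and note that $R=n^{O(1)}$.

A \emph{path system} over a set $V$ of variables consists of a set $\Omega$ of states, two states $\alpha$ and $\beta$, and formulas $\varphi_t(c,c')$ over $V$ for all $t\in[R]$ and $c,c'\in\Omega$. A set $C\subseteq V$ \emph{has a path} if there are states $c_0=\alpha,c_1,\dots,c_R=\beta$ such that $C$ satisfies $\varphi_t(c_{t-1},c_t)$ for every $t$.

Monotone formulas of polynomial size cannot express connectivity \cite{KW}. The next lemma shows that they can do so with the help of new variables of bounded total weight, even if the bound is relaxed by a polynomial factor.

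\begin{lemma}\label{lem:path}
Let $(d,D)$ be admissible. Given a path system of total size $n^{O(1)}$ and a bound $L=n^{O(1)}$, we can construct in time $n^{O(1)}$ a weighted set $V'$ of new variables and a formula $\Psi$ over $V\cup V'$ such that the following hold for every $C\subseteq V$.
\begin{enumerate}
\item[(a)] If $C$ has a path, then $C\cup C'$ satisfies $\Psi$ for some $C'\subseteq V'$ of weight at most $1$.
\item[(b)] If $C$ has no path, then $C\cup C'$ fails to satisfy $\Psi$ for every $C'\subseteq V'$ of weight at most $L$.
\end{enumerate}
\end{lemma}

We think of a formula as a game. Starting at the root, a \emph{prover} picks a child at each OR gate and a \emph{refuter} picks a child at each AND gate. The formula is false exactly when the refuter can force the play into a false subformula.

In our game the refuter runs a $D$-ary search for a faulty step in a claimed path. Sending the states seen during the search would make the formula too large. The prover therefore sends only short fingerprints, and commits to the states once, at the end. Fingerprints can mislead the search, so the refuter may return to earlier nodes, as in noisy binary search \cite{FRPU}. We bound the number of wasted moves by a weighting argument in the style of Littlestone and Warmuth \cite{LW}.

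\medskip\noindent{\bf The construction:}
\begin{enumerate}
\item Form a tree of intervals with root $[0,R]$. An interval of length greater than $1$ is an \emph{inner node}, and its children are the $D$ equal parts into which it divides. The inner nodes have depths $0,\dots,d-1$, and the leaves are the intervals $[t-1,t]$. The \emph{marks} of an inner node are the $D+1$ endpoints of its children.

\item An \emph{exploration} is a sequence $U=(u_0,\dots,u_{2d})$ of inner nodes in which $u_0$ is the root, and each later entry is the root or a child of an earlier entry. Write $U_i=(u_0,\dots,u_i)$, and let $P(U_i)$ be the set of all marks of these nodes. Then
\[
|P(U)|\le D+1+2d(D-1)\le3dD .
\]
The number $J$ of explorations is at most $(3dD)^{2d}=n^{O(1)}$.

\item For each exploration $U$, take a separate copy of a $(3dD,\Omega,JL)$-scheme. Keep $|P(U)|$ of its positions and index them by $P(U)$. Write $\Open_U$ for its formulas. All copies have the same seed set $S$ and tag set $A$. Let $V'$ be the disjoint union of their variable sets, with all weights divided by $J$.

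\item Let $\lambda$ be the least positive integer with
\begin{equation}\label{eq:lambda}
\lambda^d>4^dJ|A| .
\end{equation}
Write the states as bit strings of a common length $g=O(\log n)$. Choose a prime $p$ between $3dDg\lambda^2$ and twice this number. Since $\lambda^d\le8^dJ|A|$, admissibility gives $p^d=n^{O(1)}$.

Let $P$ be a set of at most $3dD$ marks, and let $\tau:P\to\Omega$. Concatenate the strings $\tau(t)$ in increasing order of $t$, and read the bits as the coefficients of a polynomial over $\F_p$. The \emph{fingerprint} $h_z(\tau)$ is the value of this polynomial at $z\in\F_p$. Two different functions on the same $P$ have equal fingerprints for at most a $\lambda^{-2}$ fraction of all $z$. For fixed $P$ and $z$, the fingerprint is a sum over $t\in P$, and the term for $t$ depends only on $\tau(t)$.

\item Fix an exploration $U$, elements $z_i,y_i\in\F_p$ for $0\le i<2d$, a seed $s$ and a tag $a$. Abbreviate $\Open_U(s,a,t,c)$ to $\Open(t,c)$. Let $\Test$ be the conjunction of the following formulas:
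\begin{enumerate}
\item[(T1)] $\Open(0,\alpha)$, $\Open(R,\beta)$, and $\bigvee_c\Open(t,c)$ for each $t\in P(U)$;
\item[(T2)] $\bigvee_{c,c'}\bigl(\Open(t-1,c)\wedge\Open(t,c')\wedge\varphi_t(c,c')\bigr)$ whenever $t-1,t\in P(U)$;
\item[(T3)] $\Sum_i(P(U_i),y_i)$ for $0\le i<2d$.
\end{enumerate}
Here $\Sum_i(\{t\},y)$ is the disjunction of $\Open(t,c)$ over those $c$ that contribute the term $y$ at position $t$ of the fingerprint $h_{z_i}$ on $P(U_i)$. A larger set $Q\subseteq P(U_i)$ is split into halves $Q_1,Q_2$ whose sizes differ by at most one, and
\[
\Sum_i(Q,y)=\bigvee_{y'\in\F_p}\bigl(\Sum_i(Q_1,y')\wedge\Sum_i(Q_2,y-y')\bigr).
\]

\item Finally, let
\[
\Psi=\bigwedge_{z_0}\bigvee_{y_0}\bigwedge_{u_1}\ \ \bigwedge_{z_1}\bigvee_{y_1}\bigwedge_{u_2}\ \cdots\
\bigwedge_{z_{2d-1}}\bigvee_{y_{2d-1}}\bigwedge_{u_{2d}}\ \ \bigwedge_{s\in S}\bigvee_{a\in A}\Test,
\]
where each $u_i$ ranges over the choices allowed in step 2.
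\end{enumerate}
The copy of the scheme used in $\Test$ depends on $U$, but not on the $z_i$ or $y_i$. This is what lets us choose $\lambda$ after $J$ and $|A|$ are fixed.

\begin{proof}[Proof of Lemma~\ref{lem:path}]
The recursion for $\Sum_i$ has at most $\lceil\log(3dD)\rceil=O(d)$ levels, so $\Test$ has size $(2p)^{O(d)}n^{O(1)}=n^{O(1)}$. There are $p^{4d}J|S||A|=n^{O(1)}$ tests in $\Psi$. Thus $\Psi$ can be constructed in polynomial time.

For (a), let $c_0,\dots,c_R$ be a path. In the copy belonging to $U$, take the set given by (S1) for the restriction of the path to $P(U)$. The union $C'$ of these sets has weight at most $1$. The prover answers each $z_i$ with the fingerprint of the path restricted to $P(U_i)$, and answers $s$ with the tag given by (S1). All parts of $\Test$ are then true.

For (b), suppose that $C$ has no path and that $C'$ has weight at most $L$. We evaluate all formulas on $C\cup C'$. Before scaling, the part of $C'$ in any one copy has weight at most $JL$. So each exploration $U$ has a binding seed $s_U$, which we fix.

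Call $(U,a)$ a \emph{candidate} if (T1) and (T2) hold for $U$, $s_U$ and $a$. These two conditions do not involve the $z_i$ or $y_i$, and there are at most $J|A|$ candidates. For a candidate and a mark $t\in P(U)$, exactly one state $c$ makes $\Open(t,c)$ true; call it $\tau(t)$. Then $\tau(0)=\alpha$ and $\tau(R)=\beta$, and $\varphi_t(\tau(t-1),\tau(t))$ is true whenever $t-1,t\in P(U)$. By induction on $|Q|$ in the definition of $\Sum_i$, condition (T3) holds exactly when
\begin{equation}\label{eq:hash}
h_{z_i}\bigl(\tau|_{P(U_i)}\bigr)=y_i
\end{equation}
for all $i<2d$.

\emph{The move recommended by a candidate.} Call $(t,c)$ \emph{reachable} if there are states $c_0=\alpha,\dots,c_t=c$ for which $\varphi_1(c_0,c_1),\dots,\varphi_t(c_{t-1},c_t)$ are all true. Fix a candidate. An interval $[t,t']$ with endpoints in $P(U)$ is \emph{broken} if $(t,\tau(t))$ is reachable and $(t',\tau(t'))$ is not. The root is broken, since $C$ has no path. A broken node that occurs in $U$ has a broken child. No leaf is broken, by (T2).

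For $0\le i\le2d$, descend from the root as follows. As long as the current node occurs in $U_i$, move to its leftmost broken child. The descent stops at a broken node outside $U_i$, which we call the \emph{recommendation at stage $i$}. Let $\delta_i$ be its depth. We record three facts.
\begin{itemize}
\item The recommendation depends only on $U_i$ and $\tau|_{P(U_i)}$.
\item It is an inner node and a child of an entry of $U_i$. So $\delta_i<d$, and for $i<2d$ it is an allowed choice of $u_{i+1}$.
\item We have $\delta_{i+1}\ge\delta_i$. The inequality is strict if $u_{i+1}$ is the recommendation at stage $i$.
\end{itemize}

\emph{The refuter's strategy.} At stage $i$ of a play, the nodes $u_0,\dots,u_i$ and the values $z_k,y_k$ for $k<i$ have been chosen. A candidate is \emph{alive} if its exploration begins with $u_0,\dots,u_i$ and it satisfies \eqref{eq:hash} for all indices below $i$. Give each alive candidate the mass $\lambda^{-\delta_i}$, and let $W_i$ be the total mass. Clearly $W_0\le J|A|$. We show that the refuter can ensure
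\begin{equation}\label{eq:drop}
W_{i+1}\le 2W_i/\lambda .
\end{equation}

Group the alive candidates into classes according to $\tau|_{P(U_i)}$, and let $m_1,m_2,\dots$ be the masses of the classes. Consider the sum of $m_km_l$ over all ordered pairs of different classes with equal fingerprints at $z$. Its average over $z$ is at most $W_i^2/\lambda^2$. The refuter picks a value $z_i$ for which the sum is at most this bound.

The prover now picks $y_i$. If no class has fingerprint $y_i$, then $W_{i+1}=0$ whatever the refuter does. Otherwise let $\omega$ be the total mass of the classes with this fingerprint, and let $m$ be the largest of their masses. Summing over these classes gives
\[
(\omega-m)^2\le\omega(\omega-m)\le\sum_k m_k(\omega-m_k)\le W_i^2/\lambda^2 .
\]
All members of a class make the same recommendation. Among the classes with fingerprint $y_i$, the refuter takes one of mass $m$ and plays its recommendation as $u_{i+1}$. Each member of that class that stays alive has its mass divided by at least $\lambda$, and no candidate gains mass. Hence $W_{i+1}\le m/\lambda+(\omega-m)\le2W_i/\lambda$, which is \eqref{eq:drop}.

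By \eqref{eq:lambda} and \eqref{eq:drop},
\[
W_{2d}\le4^dJ|A|\,\lambda^{-2d}<\lambda^{-d}.
\]
An alive candidate has mass greater than $\lambda^{-d}$, so none is alive at stage $2d$. The refuter now plays $s_U$, where $U$ is the exploration just completed. If $\Test$ were true for the prover's tag $a$, then $(U,a)$ would be an alive candidate. So $\Test$ is false, and hence $\Psi$ is false.
\end{proof}

\subsection{Long strings}

We tag a string by the values of its polynomial at two points. The partial sums of these two evaluations form a path, which Lemma~\ref{lem:path} can check. The second point is what keeps the number of possible prefixes from growing along the path.

\begin{lemma}\label{lem:boost}
If $(d,D)$ is admissible, then the length $R=D^d$ is feasible.
\end{lemma}
\begin{proof}
Let $|\Sigma|=L=n^b$, and put
\[
\ell=2RL+1,\qquad \theta=\frac1{2R\ell},\qquad M=\ell/\theta .
\]
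Choose a prime $q=n^{O(1)}$ with $q>2R(M|\Sigma|)^2$, and regard $\Sigma$ as a subset of $\F_q$. For a string $\pi$ of length $t\le R$, let $F_\pi(X)=\sum_{i=1}^t\pi_iX^i$. The polynomials of two different strings of the same length agree at no more than $R$ points.

Let $V_0$ consist of variables $[t,x,e]$ for $t\in[R]$ and $x,e\in\F_q$, each of weight $1/(2Rq)$. The seeds are the pairs $(x,y)\in\F_q^2$, and the tags are the pairs $a\in\F_q^2$. There are $I=q^4R|\Sigma|$ tuples $((x,y),a,j,\sigma)$. For each tuple we define a path system over $V_0$, with $\Omega=\F_q^2$, $\alpha=(0,0)$ and $\beta=a$. Allow a step from $c$ to $c'=(c'_1,c'_2)$ at time $t$ if $c'-c=(\rho x^t,\rho y^t)$ for some $\rho\in\Sigma$, where we insist on $\rho=\sigma$ when $t=j$. For an allowed step put
\[
\varphi_t(c,c')=[t,x,c'_1]\wedge[t,y,c'_2].
\]
For any other step, $\varphi_t(c,c')$ is false.

Apply Lemma~\ref{lem:path} to each of these systems with the bound $2IL$. Use separate new variables for each tuple, and divide their weights by $2I$. The resulting formula is $\Open((x,y),a,j,\sigma)$. This takes polynomial time.

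Say that a set $C$ \emph{records} a string $\pi$ of length $t$ at $x$ if $[t,x,F_\pi(x)]\in C$. Say that $\tau\in\Sigma^R$ is \emph{supported} at $(x,y)$ if $C$ records every nonempty prefix of $\tau$ at both $x$ and $y$. Then $C\cap V_0$ has a path for the tuple $((x,y),a,j,\sigma)$ exactly when some supported string $\tau$ has
\begin{equation}\label{eq:open}
\tau_j=\sigma\qquad\text{and}\qquad (F_\tau(x),F_\tau(y))=a .
\end{equation}

To prove (S1), start with the variables that record every nonempty prefix of $\tau$ at every point. They have total weight $1/2$. For each tuple for which this set has a path, add the new variables given by Lemma~\ref{lem:path}(a). These have total weight at most $1/2$. For the seed $(x,y)$, use the tag $(F_\tau(x),F_\tau(y))$.

To prove (S2), let $C$ have weight at most $L$, so that $|C\cap V_0|\le2RLq$. Let $\mu(\pi)$ be the fraction of points of $\F_q$ at which $C$ records $\pi$. We claim that every $\Gamma\subseteq\Sigma^t$ with $|\Gamma|\le M|\Sigma|$ satisfies
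\begin{equation}\label{eq:list}
\sum_{\pi\in\Gamma}\mu(\pi)\le\ell .
\end{equation}
Indeed, $\pi$ is recorded by $q\mu(\pi)$ variables of $C$, and two different strings share at most $R$ of these variables. By inclusion--exclusion, $q\sum_\pi\mu(\pi)\le2RLq+|\Gamma|^2R\le\ell q$.

Let $\Lambda_0$ contain only the empty string. For $t\in[R]$, let $\Gamma_t$ be the set of all one-symbol extensions of strings in $\Lambda_{t-1}$, and let
\[
\Lambda_t=\{\pi\in\Gamma_t:\mu(\pi)\ge\theta\}.
\]
If $|\Lambda_{t-1}|\le M$, then \eqref{eq:list} applies to $\Gamma_t$ and gives $|\Lambda_t|\le\ell/\theta=M$. By induction, both statements hold for all $t$.

Choose $x$ and $y$ independently and uniformly at random. The probability that, for some $t$, a string of $\Gamma_t\setminus\Lambda_t$ is recorded at both points is at most
\[
\sum_{t=1}^R\ \sum_{\pi\in\Gamma_t\setminus\Lambda_t}\mu(\pi)^2\le R\,\theta\,\ell=\frac12 .
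\]
The probability that two strings of $\Lambda_R$ have polynomials that agree at $x$ is at most $M^2R/q<1/2$. Fix a seed $(x,y)$ that avoids both events.

If $\tau$ is supported at this seed, then by induction its prefix of length $t$ lies in $\Lambda_t$. Hence $\tau\in\Lambda_R$. It follows that each tag belongs to at most one supported string.

Now suppose that $C$ satisfies $\Open((x,y),a,j,\sigma)$. Before scaling, the members of $C$ among the new variables of this tuple have weight at most $2IL$. By Lemma~\ref{lem:path}(b), the set $C\cap V_0$ has a path. By \eqref{eq:open}, $\sigma$ is then symbol $j$ of the unique supported string with tag $a$. So the seed is binding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Apply Lemma~\ref{lem:boost} three times, with the following parameters.
\[
\begin{array}{c|c|c}
d & D & \text{resulting feasible length } D^d\\ \hline
\lfloor(\log\log n)/6\rfloor & 2 & \ge\tfrac12(\log n)^{1/6}\\
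\lceil3\log\log n\rceil & 2 & \ge(\log n)^3\\
\lceil\log n/\log\log n\rceil & \lceil\log n\rceil & \ge n
\end{array}
\]
For large $n$, every row has $d\ge2$, $D\le2^d$ and $(dD\log n)^d=n^{O(1)}$. In the first row, $3dD$ is feasible by Lemma~\ref{lem:cube}. In each later row, $3dD$ is at most the length obtained in the row above. So all three pairs are admissible.
\end{proof}

\section{Hardness for Cut Problems}

In this section we transfer Theorem~\ref{thm:mmsa} to graphs. The labeled problems follow at once. \textsc{Directed Multicut} needs more work, because each of its arcs is paid for separately.

\subsection{Labeled cuts and paths}

We use the standard \emph{network} of a formula. A leaf becomes a single arc from a source to a sink, labeled by its variable. An OR gate joins the networks of its children in series, and an AND gate joins them in parallel. By induction, a set satisfies the formula exactly when deleting the arcs with labels in the set separates the source from the sink. This remains true if directions are ignored.

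If series and parallel are interchanged, then a set satisfies the formula exactly when it contains all labels of some source--sink path. In both networks, subdividing each edge into two edges with the same label makes the graph simple. Theorem~\ref{thm:mmsa} thus gives the following.

\begin{corollary}\label{cor:label}
For some constant $c>0$, \textsc{Label Cut} and \textsc{Label Path} are \np-hard to approximate within $N^c$, even on undirected series-parallel graphs.
\end{corollary}

\subsection{The reduction to \textsc{Directed Multicut}}

\begin{theorem}\label{thm:multicut}
For some constant $c>0$, \textsc{Directed Multicut} is \np-hard to approximate within $N^c$, even on unweighted acyclic graphs.
\end{theorem}

We first replace the formula by many formulas, none of which repeats a variable. We then lay their networks along lines in a grid, where they share arcs. The directions of the lines are in convex position, so a path that leaves its line cannot reach its own sink. This second step adapts the labeling scheme of Chuzhoy and Khanna \cite{CK}. The use of convexity goes back to Behrend \cite{Behrend}, and Hesse \cite{Hesse} used it to force unique paths in directed graphs.

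\medskip\noindent{\bf The reduction:} Let $\Phi$ be a formula without constants. Let $V$ be the set of variables that occur in it, and number its leaves $0,\dots,m-1$.
\begin{enumerate}
\item Choose a prime $p$ between $m(m+1)$ and $2m(m+1)$. Let $Y=V\times\F_p$; thus each variable has $p$ copies. For $\alpha,\beta\in\F_p$ with $\alpha\ne0$, obtain $\Phi_{\alpha,\beta}$ from $\Phi$ by replacing leaf $i$, with variable $v$, by
\[
\bigwedge_{k=0}^{m}\bigl(v,\ \alpha\,(i(m+1)+k)+\beta\bigr).
\]
The numbers $i(m+1)+k$ are distinct modulo $p$, so no member of $Y$ occurs twice in $\Phi_{\alpha,\beta}$.

\item Let $\cN_1,\dots,\cN_M$ be the networks of these $M=p(p-1)$ formulas. Let $a_i$ and $b_i$ be the source and sink of $\cN_i$, and let $Z$ be the largest number of nodes in one network. Put $T=2MZ$ and $Q=TM^2$.

\item A \emph{site} is a pair in $[T]\times\mathbb Z_Q^2$. A \emph{line of type $i$} is a pair $\ell=(i,y)$ with $i\in[M]$ and $y\in\mathbb Z_Q^2$. Its site at time $t\in[T]$ is
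\[
\ell(t)=\bigl(t,\ y+t\,(i,i^2)\bigr).
\]
Each site lies on exactly one line of each type.

\item For each site $\pi$ and each label $u\in Y$, create a \emph{light} arc $e(\pi,u)$ with two new endpoints. For each line $\ell$ of type $i$, each $t\in\{0,\dots,T\}$ and each node $z$ of $\cN_i$, create a node $(\ell,t,z)$.

\item For each line $\ell$ of type $i$ and each $t\in[T]$, add the following \emph{heavy} arcs.
\begin{enumerate}
\item For each node $z$ of $\cN_i$, add an arc from $(\ell,t-1,z)$ to $(\ell,t,z)$.
\item For each arc $zz'$ of $\cN_i$, with label $u$, add an arc from $(\ell,t-1,z)$ to the tail of $e(\ell(t),u)$, and an arc from the head of $e(\ell(t),u)$ to $(\ell,t,z')$.
\end{enumerate}

\item For each line $\ell$ of type $i$, make $(\ell,0,a_i)$ and $(\ell,T,b_i)$ a source--sink pair. Replace each heavy arc by $TQ^2|Y|+1$ parallel paths of length two. Call the resulting instance $G$.
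\end{enumerate}

The graph is acyclic and has size polynomial in that of $\Phi$. Let $\Opt(G)$ be the size of a smallest multicut. Let $\Opt'$ be the size of a smallest subset of $Y$ that satisfies all formulas $\Phi_{\alpha,\beta}$. The next two lemmas give
\[
\tfrac14\,pTQ^2\,\Opt(\Phi)\le\Opt(G)\le pTQ^2\,\Opt(\Phi).
\]
With Lemma~\ref{lem:gap}, this yields a gap of $n/4$ on graphs with $n^{O(1)}$ nodes, and so proves Theorem~\ref{thm:multicut}.

\begin{lemma}
$\frac12\,p\,\Opt(\Phi)\le\Opt'\le p\,\Opt(\Phi)$.
\end{lemma}
\begin{proof}
If $C$ satisfies $\Phi$, then $C\times\F_p$ satisfies every $\Phi_{\alpha,\beta}$. This gives the upper bound.

For the lower bound we use two-point sampling \cite{CG}. Let $X\subseteq Y$ satisfy every $\Phi_{\alpha,\beta}$, and let $C$ be the set of variables with more than $p/2$ copies in $X$. Since $|X|\ge p|C|/2$, it suffices to show that $C$ satisfies $\Phi$.

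Choose $(\alpha,\beta)$ uniformly at random, and consider a leaf whose variable $v$ is not in $C$. Each of the $m+1$ copies that replace this leaf lies outside $X$ with the same probability $\gamma\ge1/2$. Any two of them form a uniformly random pair of distinct copies of $v$, so these events have pairwise nonpositive covariance. By Chebyshev's inequality, all $m+1$ copies lie in $X$ with probability at most
\[
\frac{1-\gamma}{\gamma(m+1)}\le\frac1{m+1}.
\]
There are only $m$ leaves. So for some $(\alpha,\beta)$, every leaf with a variable outside $C$ is replaced by a false conjunction. As $X$ satisfies $\Phi_{\alpha,\beta}$, monotonicity shows that $C$ satisfies $\Phi$.
\end{proof}

\begin{lemma}
$\frac12\,TQ^2\,\Opt'\le\Opt(G)\le TQ^2\,\Opt'$.
\end{lemma}
\begin{proof}
Say that $X\subseteq Y$ \emph{cuts} $\cN_i$ if every path from $a_i$ to $b_i$ has a label in $X$. Then $\Opt'$ is the least size of a set that cuts all $M$ networks.

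For the upper bound, let $X$ cut all the networks. Delete $e(\pi,u)$ for every site $\pi$ and every $u\in X$; these are $TQ^2|X|$ arcs. Suppose that a path still joins the pair of a line $\ell$ of type $i$. For each $t=0,\dots,T$, the path visits exactly one node of the form $(\ell_t,t,z_t)$. We have $\ell_0=\ell_T=\ell$, and $\ell_{t-1}(t)=\ell_t(t)$ for all $t\in[T]$. Let $i_t$ be the type of $\ell_t$. Adding the displacements from $\ell(1)$ to $\ell(T)$ gives
\[
\sum_{t=1}^{T-1}(i_t,i_t^2)\equiv(T-1)\,(i,i^2)\pmod Q .
\]
All coordinates on both sides lie between $0$ and $Q-1$, so equality holds over the integers. It follows that $\sum_{t=1}^{T-1}(i_t-i)^2=0$. Thus every $\ell_t$ has type $i$. Lines of the same type with a common site are equal, so $\ell_t=\ell$ for all $t$.

Each label occurs at most once in $\cN_i$. Hence, for each $t$, either $z_t=z_{t-1}$, or $\cN_i$ has an arc $z_{t-1}z_t$ with a label outside $X$. This gives a path from $a_i$ to $b_i$ that avoids $X$, a contradiction.

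For the lower bound, take a smallest multicut. By the upper bound it has at most $TQ^2|Y|$ arcs. So for every heavy arc, one of the paths that replace it is untouched. For a site $\pi$, let $X_\pi$ be the set of labels $u$ such that $e(\pi,u)$ is deleted.

Fix a line $\ell$ of type $i$. Let $B_t$ be the set of nodes $z$ of $\cN_i$ such that $(\ell,t,z)$ is still reachable from $(\ell,0,a_i)$. Then
\[
a_i\in B_0\subseteq B_1\subseteq\dots\subseteq B_T\qquad\text{and}\qquad b_i\notin B_T .
\]
If $X_{\ell(t)}$ does not cut $\cN_i$, then some arc with a label outside $X_{\ell(t)}$ leaves $B_{t-1}$. In that case $B_t$ is larger than $B_{t-1}$. This can happen for at most $Z$ values of $t$.

There are $MQ^2$ lines, and every site lies on a line of every type. So there are at most $MQ^2Z=TQ^2/2$ sites $\pi$ for which $X_\pi$ fails to cut some network. At each of the other sites, of which there are at least $TQ^2/2$, the multicut contains at least $\Opt'$ light arcs.
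\end{proof}

The usual greedy covering argument carries the result over to sparsest cuts.

\begin{corollary}\label{cor:sparsest}
For some constant $c>0$, \textsc{Directed Sparsest Cut} has no polynomial-time $N^c$-approximation unless $\p=\np$, even on unweighted acyclic graphs.
\end{corollary}
\begin{proof}
Suppose that we have a $\gamma$-approximation, and let $G$ be a multicut instance with $k$ pairs. Run the algorithm repeatedly on the graph of $G$, each time with the pairs that no earlier output has separated. When $j$ pairs remain, an optimal multicut has ratio $\Opt(G)/j$. So the output has at most $\gamma\,\Opt(G)/j$ arcs per newly separated pair. The union of the outputs is therefore a multicut of size at most $\gamma(1+\ln k)\Opt(G)$. Since $k\le N^2$, the claim follows with half the exponent of Theorem~\ref{thm:multicut}.
\end{proof}

\section{Conclusions}

We showed that $\p\ne\np$ suffices to rule out $N^c$-approximations for MMSA on formulas, \textsc{Label Cut}, \textsc{Label Path}, \textsc{Directed Multicut} and \textsc{Directed Sparsest Cut}. Under this assumption, the best polynomial-time approximation ratio for each of them is $N^{\Theta(1)}$. Our exponent is very small, because every use of Lemma~\ref{lem:boost} raises the size to a constant power. We have not tried to optimize it, and the true exponents remain open.

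Our formulas have unbounded depth: the last use of Lemma~\ref{lem:path} has $\Theta(\log n/\log\log n)$ rounds. Moreover, the refuter's moves depend on the given set of true variables and on the prover's earlier answers. For these reasons the construction does not prove the sliding scale conjecture. A natural intermediate question is whether MMSA is \np-hard to approximate within a polynomial factor at some fixed depth. At depth three this is the \textsc{Red-Blue Set Cover} problem \cite{CMV}.

\end{document}
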